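\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}

\begin{document}

\title{Large systoles of hyperbolic manifolds and regular graphs}
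\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the largest systole of a closed hyperbolic $n$-manifold of volume at most $V$ is, for large $V$, within a universal factor of $\frac1n\log V$. For complex hyperbolic $n$-manifolds, we show that the elementary volume bound on the systole is sharp up to a factor of $\frac{n+1}{n+2}$. The $p$-adic version of the latter construction yields, for each prime $p$, graphs on $N\to\infty$ vertices that are $(p+1)$-regular of girth at least $\frac32\log_p N-O(1)$, or $(p^3+1)$-regular of girth at least $\frac85\log_{p^3}N-O(1)$. This passes the constant $\frac43$ of Weiss, Margulis, and Lubotzky--Phillips--Sarnak. In particular, we improve the exponent in the lower bound for Erd\H{o}s's girth problem for all girths at least $22$.
\end{abstract}

\maketitle

Every closed negatively curved manifold $M$ has a shortest closed geodesic, whose length $\sys(M)$ is called the {\em systole} of $M$. Douba and Huang \cite{DH} showed that, in each dimension, the systoles of closed hyperbolic manifolds are dense in $(0,+\infty)$. Their construction, which refines one of Agol \cite{Agol}, starts from an arithmetic manifold whose systole already exceeds the desired length. It thus leads to an older question, discussed for instance by Gromov \cite{Gromov}: how much volume does a large systole require?

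Since every open ball of radius $\sys(M)/2$ embeds in $M$, the quantity
\[
\sigma_n:=\limsup_{\vol(M)\to\infty}\frac{\sys(M)}{\log\vol(M)},
\]
where $M$ ranges over closed hyperbolic $n$-manifolds, is at most $2/(n-1)$. Our first result is that this is the correct order of magnitude.

\begin{theorem}\label{thm:real}
Let $n\geq2$ and $\epsilon>0$. For every sufficiently large $L$, there is a closed arithmetic hyperbolic $n$-manifold of systole at least $L$ and volume at most $e^{(2+\epsilon)(n-1)L}$. In particular,
\[
\frac{1}{2(n-1)}\leq\sigma_n\leq\frac{2}{n-1}.
\]
\end{theorem}

The bound $\sigma_2\geq4/3$ is due to Buser--Sarnak \cite{BS}, and the bound $\sigma_3\geq2/3$ to Katz--Schaps--Vishne \cite{KSV}. Murillo \cite{Murillo} extended these to $\sigma_n\geq 8/(n(n+1))$ using principal congruence covers, and showed with D\'oria that this constant is optimal for such covers. We know of no better lower bound in the literature. Theorem \ref{thm:real} improves on Murillo's bound for $n\geq14$, and replaces its order $n^{-2}$ by $n^{-1}$.

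For complex hyperbolic manifolds we can say more. We normalize the holomorphic sectional curvature to be $-4$. A ball of radius $r$ in complex dimension $n$ then has volume $\frac{\pi^n}{n!}\sinh^{2n}(r)$, so that $\sys(M)\leq\frac1n\log\vol(M)+O(1)$. Here too the known constructions have a constant of order $n^{-2}$; see Kim \cite{Kim}.

\begin{theorem}\label{thm:complex}
For each $n\geq1$, there are a constant $C$ and closed arithmetic complex hyperbolic $n$-manifolds $M$ of arbitrarily large volume such that
\[
\sys(M)\geq\frac{n+1}{n+2}\cdot\frac1n\log\vol(M)-C.
\]
\end{theorem}

The proof of Theorem \ref{thm:complex} also applies to trees, where it has its most notable consequences. The systole of a graph is its {\em girth}, and for a $d$-regular graph on $N$ vertices, with $d\geq3$, the volume bound says that the girth is at most $2\log_{d-1}N+2$. Erd\H{o}s and Sachs \cite{ES} showed that girth $\log_{d-1}N-O(1)$ can be attained. The constant $1$ was raised to $4/3$ for $d=3$ by Weiss \cite{Weiss}, using the sextet graphs of Biggs--Hoare \cite{BH}, and for $d=p+1$ with $p$ prime by Margulis \cite{Margulis} and Lubotzky--Phillips--Sarnak \cite{LPS}. To our knowledge, the constant $4/3$ has not since been exceeded for any fixed degree.

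\begin{theorem}\label{thm:graphs}
Let $p$ be a prime, and let $(d,\kappa)$ be either $(p+1,\frac32)$ or $(p^3+1,\frac85)$. There are a constant $C$ and connected $d$-regular bipartite graphs, with arbitrarily large number $N$ of vertices, whose girth is at least
\[
\kappa\log_{d-1}N-C.
\]
\end{theorem}

In particular, there are cubic graphs of girth at least $\frac32\log_2N-O(1)$. Letting the degree grow instead of the girth, we obtain the following.

\begin{corollary}\label{cor:erdos}
For each $k\geq2$ there is a constant $c>0$ such that, for every sufficiently large $N$, some bipartite graph on $N$ vertices has girth at least $2k+2$ and has at least $cN^{1+\frac{4}{5k+4}}$ edges.
\end{corollary}

A graph of this girth has $O(N^{1+1/k})$ edges, and Erd\H{o}s's girth conjecture \cite{Erdos} asserts that this is sharp. The best general lower bound that we know of is due to Lazebnik--Ustimenko--Woldar \cite{LUW}, and has exponent $1+\frac{2}{3k-3}$ for odd $k$ and $1+\frac{2}{3k-2}$ for even $k$. The exponent in Corollary \ref{cor:erdos} is larger for every $k\geq10$.

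The following remark explains where the proofs come from.

\begin{remark}\label{rem:quaternion}
We recall the source of the constant $4/3$. Let $\Gamma$ be the group of elements of reduced norm $1$ in an order of an indefinite quaternion division algebra over $\Q$, and let $\Gamma(q)$ be its principal congruence subgroup of level $q$. If $\gamma\in\Gamma(q)$ is nontrivial, then $\Nrd(\gamma-1)=2-\tr(\gamma)$ is a nonzero multiple of $q^2$. The translation length of $\gamma$ is therefore at least $4\log q-O(1)$, whereas $\Gamma(q)$ has index $O(q^3)$.

In a division algebra of degree $m$, the reduced norm of $\gamma-1$ is still nonzero, and is divisible by $q^m$. If $\gamma$ acts on a space of rank one through a unitary group, then only one of its $m$ eigenvalues can be large, and that eigenvalue must account for the whole factor $q^m$. This will prove Theorems \ref{thm:complex} and \ref{thm:graphs}. Unitary groups of cubic division algebras were used by Ballantine--Ciubotaru \cite{BC} to construct Ramanujan bigraphs, and the nonvanishing of reduced norms of differences is a standard device in coding theory \cite{SRS}.

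The argument fails for real hyperbolic lattices of simplest type in high dimensions, since these contain many elements with eigenvalue $1$. To prove Theorem \ref{thm:real}, we instead pass to a congruence cover of negligible degree in which every short closed geodesic is detected by most members of a family of maps to free groups. We then use these maps to build a random cover. The maps record crossings with totally geodesic hypersurfaces, as in work of Lubotzky \cite{Lubotzky}, and the probability estimate is adapted from Gamburd--Hoory--Shahshahani--Shalev--Vir\'ag \cite{GHSSV}.
\end{remark}

We first fix notation for Theorem \ref{thm:real}. Equip $\R^{n+1}$ with the bilinear form $\langle\cdot,\cdot\rangle$ whose matrix is $\mathrm{diag}(1,\dots,1,-\sqrt2)$, and take for $\Hyp^n$ one sheet of the hyperboloid $\langle x,x\rangle=-1$. The isometries of $\Hyp^n$ whose matrices have entries in $\Q(\sqrt2)$ form a dense subgroup $G$ of $\mathrm{Isom}(\Hyp^n)$. Those with entries in $\Z[\sqrt2]$ form a uniform lattice $\Gamma(1)$ \cite{BHC}, which is commensurated by $G$. For an integer $q\geq1$, the subgroup $\Gamma(q)<\Gamma(1)$ of matrices congruent to the identity modulo $q$ has index at most $q^a$, where $a=2(n+1)^2$. We set $\Gamma=\Gamma(4)$, which is torsion-free by Minkowski's lemma.

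Let $e_1$ be the first basis vector. For $v\in\Gamma e_1$, let $H_v\subset\Hyp^n$ be the hyperplane orthogonal to $v$, cooriented by $v$. Then
\begin{equation}\label{eq:separation}
\dist(H_v,\gamma H_v)\geq\log q\qquad\text{whenever } q\geq4,\ \gamma\in\Gamma(q),\text{ and }\gamma v\neq v.
\end{equation}
Indeed, the number $t=\langle v,\gamma v\rangle-1$ lies in $q\Z[\sqrt2]$. The Galois conjugates of $v$ and $\gamma v$ are distinct unit vectors for a positive definite form, so the Galois conjugate $t'$ of $t$ satisfies $0<|t'|\leq2$. Hence $|t|\geq q^2/2$, and
\[
\cosh\dist(H_v,\gamma H_v)=|\langle v,\gamma v\rangle|\geq q^2/2-1\geq q.
\]
In particular, $\calH:=\{H_v: v\in\Gamma e_1\}$ is a family of hyperplanes at pairwise distance greater than $1$, whose coorientations are preserved by $\Gamma$. We say that a geodesic segment {\em crosses} a family of hyperplanes if some member of the family strictly separates its endpoints.

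The next lemma is a soft form of the equidistribution of Hecke points; compare Burger--Sarnak \cite{BuS}.

\begin{lemma}\label{lem:crossing}
For every $\eta>0$, there are $T>0$ and $g_1,\dots,g_D\in G$ such that each geodesic segment of length $T$ in $\Hyp^n$ crosses $g_i\calH$ for all but at most $\eta D$ indices $i$.
\end{lemma}

\begin{proof}
Let $U_T$ be the set of unit tangent vectors to $\Hyp^n$ that are initial vectors of segments of length $T$ crossing $\calH$. This set is open and $\Gamma$-invariant. By ergodicity of the geodesic flow on $\Gamma\backslash\Hyp^n$, the normalized Liouville measure of $\Gamma\backslash U_T$ tends to $1$ as $T\to\infty$. For large $T$, there is thus a continuous $\Gamma$-invariant function $\psi$ on the unit tangent bundle of $\Hyp^n$, with values in $[0,1]$, that vanishes off $U_T$ and has mean greater than $1-\eta$.

By an {\em average} of $\psi$ we mean a function $\frac1D\sum_{i=1}^D\psi\circ g_i^{-1}$ with $g_i\in G$, repetitions being allowed. It suffices to find an average whose minimum exceeds $1-\eta$. Every average is invariant under a finite-index subgroup of $\Gamma$ and has the same mean as $\psi$. The averages are also equicontinuous, since $G$ acts isometrically on the unit tangent bundle.

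Let $\mu$ be the supremum of the minima of all averages. Averaging a function over its finitely many $\Gamma$-translates does not decrease its minimum. By the Arzel\`a--Ascoli theorem, there is therefore a uniform limit $\phi$ of $\Gamma$-invariant averages with $\min\phi=\mu$. Suppose that $\phi$ is not constant. Since $G$ is dense, finitely many $G$-translates of the nonempty open set $\{\phi>\mu\}$ cover a compact fundamental domain for $\Gamma$. Averaging the corresponding translates of $\phi$, and then averaging over $\Gamma$, we obtain a uniform limit of averages of $\psi$ whose minimum is greater than $\mu$. This is a contradiction. Hence $\phi$ is constant, and $\mu$ is the mean of $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Fix an integer $J\geq2$, and apply Lemma \ref{lem:crossing} with $\eta=1/(3J^2)$. Choose an integer $b\geq1$ such that all the matrices $bg_i^{\pm1}$ have entries in $\Z[\sqrt2]$. Implied constants below may depend on $n$ and on these choices, but not on $L$.

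Given $L>2JT$, set $R=L/J$, let $q$ be the least multiple of $4$ with $\log q\geq R$, and put $\Lambda=\Gamma(b^2q)$. Then
\[
[\Gamma:\Lambda]=O(e^{aL/J}),\qquad\text{and}\qquad g_i^{-1}\Lambda g_i\subset\Gamma(q)\ \text{ for all } i.
\]
Thus $\Lambda$ preserves each cooriented family $g_i\calH$. By \eqref{eq:separation}, distinct members of $g_i\calH$ at distance less than $R$ from each other lie in distinct $\Lambda$-orbits.

We now define random homomorphisms $\rho_1,\dots,\rho_D:\Lambda\to\SL_2(\F_p)$, for a prime $p>2L$ to be chosen. For each $i$ and each $\Lambda$-orbit $x$ in $g_i\calH$, choose a vector $u_x\in\F_p^2$ uniformly at random, all choices being independent. Let $N_x$ be the endomorphism $z\mapsto\det(u_x,z)\,u_x$ of $\F_p^2$. Since $N_x^2=0$, the matrices $1+N_x$ and $1-N_x$ are mutually inverse elements of $\SL_2(\F_p)$. Fix a point $o\in\Hyp^n$ lying on no member of any $g_i\calH$. To define $\rho_i(\lambda)$, follow a generic path from $o$ to $\lambda o$, and multiply, in order, one factor $1\pm N_x$ for each crossing with a member of $g_i\calH$. Here $x$ is the orbit of that member, and the sign records the direction of the crossing. As the members of $g_i\calH$ are disjoint, the result does not depend on the path, and $\rho_i$ is a homomorphism.

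Let $\lambda\in\Lambda$ be a nontrivial element of translation length $\ell\leq L$, and let $c:\R\to\Hyp^n$ be its axis, parametrized by arclength. We claim that
\begin{equation}\label{eq:probability}
\mathbb{P}\big[\tr\rho_i(\lambda)=2\text{ for all }i\big]\leq(2L/p)^{(1-1/J)D}.
\end{equation}
Call an index $i$ {\em good} if each of the segments $c([jR/2,\,jR/2+T])$, for $0\leq j\leq2J$, crosses $g_i\calH$. All but at most $(2J+1)\eta D\leq D/J$ indices are good.

Fix a good index $i$. Since $R/2+T<R$, the axis crosses $g_i\calH$ during the interval $(t,t+R)$ for every $t\in[0,\ell)$, and hence, by periodicity, for every $t\in\R$. Consecutive members of $g_i\calH$ along the axis therefore lie in distinct $\Lambda$-orbits. It follows that $\rho_i(\lambda)$ is conjugate to a product
\[
(1\pm N_{x_1})\cdots(1\pm N_{x_r}),
\]
where $2\leq r\leq L$ and $x_j\neq x_{j+1}$ for all $j\in\Z/r\Z$. The trace of this product is a polynomial of degree at most $2r$ in the coordinates of the $u_x$. Its homogeneous part of degree $2r$ is
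\[
\pm\tr(N_{x_1}\cdots N_{x_r})=\pm\prod_{j\in\Z/r\Z}\det(u_{x_j},u_{x_{j+1}}),
\]
which is a nonzero polynomial over $\F_p$. By the Schwartz--Zippel lemma \cite{Schwartz}, the trace equals $2$ with probability at most $2r/p\leq2L/p$. Since the $\rho_i$ are independent, this proves \eqref{eq:probability}.

Next we count the conjugacy classes in $\Lambda$ of nontrivial elements of translation length at most $L$. Each contains an element $\gamma\delta\gamma^{-1}$, where $\gamma$ belongs to a fixed set of coset representatives for $\Lambda$ in $\Gamma$, and the axis of $\delta\in\Gamma$ meets a fixed compact fundamental domain for $\Gamma$. Such a $\delta$ moves $o$ by at most $L+O(1)$, so there are $O(e^{(n-1)L})$ possibilities for $\delta$. The number of classes is thus at most
\[
B:=C\,e^{(n-1+a/J)L}
\]
for some constant $C\geq1$ independent of $L$.

Choose the prime $p$ in the interval $(P,2P]$, where $P=2L\cdot B^{\frac{J}{(J-1)D}}$. By \eqref{eq:probability}, the expected number of these classes on which every $\rho_i$ has trace $2$ is less than $1$. We may therefore fix the $\rho_i$ so that there is no such class. Let $\Lambda$ act on $(\F_p^2\setminus\{0\})^D$ through $(\rho_1,\dots,\rho_D)$, and let $\Lambda'$ be the stabilizer of a point. An element of $\SL_2(\F_p)$ fixing a nonzero vector has trace $2$, so the closed arithmetic manifold $M=\Lambda'\backslash\Hyp^n$ has systole greater than $L$. Moreover, $[\Lambda:\Lambda']\leq p^{2D}\leq(4L)^{2D}B^{2J/(J-1)}$, whence
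\[
\log\vol(M)\leq\left(\frac aJ+\frac{2J}{J-1}\Big(n-1+\frac aJ\Big)\right)L+O(\log L).
\]
The coefficient of $L$ tends to $2(n-1)$ as $J\to\infty$, which completes the proof.
\end{proof}

We turn to Theorems \ref{thm:complex} and \ref{thm:graphs}, and reuse the symbols $\Gamma$ and $\Gamma(q)$ for the groups that appear there. Fix an integer $m\geq2$, an imaginary quadratic field $E$, and a prime that splits in $E$. By the Albert--Brauer--Hasse--Noether theorem, there is a central division $E$-algebra $A$ of degree $m$ whose local invariants are $1/m$ and $-1/m$ at the two places above this prime, and are zero elsewhere. Because the invariants above each place of $\Q$ sum to zero, $A$ admits an involution $*$ that restricts to complex conjugation on $E$; see \cite[Ch.~10, \S2]{Scharlau}. Let $\bG$ be the $\Q$-group with
\[
\bG(\Q)=\{x\in A: xx^*=1,\ \Nrd(x)=1\}.
\]
It is a simply connected form of $\SL_m$. It is anisotropic over $\Q$, since $A$ has no nonzero nilpotent elements.

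If $v$ is a place of $\Q$ that does not split in $E$, then $A\otimes\Q_v$ is a matrix algebra over the field $E_v=E\otimes\Q_v$. The involution $*$ is then adjoint to a nondegenerate Hermitian form $\beta_v$ on $E_v^m$, and $\bG(\Q_v)=\SU(\beta_v)$. For a nonzero $h\in A$ with $h^*=h$, we may {\em twist} $*$ by $h$, that is, replace it by $x\mapsto h^{-1}x^*h$. This replaces $\beta_v$ by $\beta_v(h\,\cdot,\cdot)$. The $*$-fixed elements form a $\Q$-vector space, and isometry classes of nondegenerate Hermitian forms over $E_v$ are open. By weak approximation, we may thus prescribe the isometry class of $\beta_v$ at any finite set of nonsplit places.

Having chosen $*$, fix an order $\calO$ in $A$, and write $\calO_v=\calO\otimes\Z_v$. Call a prime $v$ {\em regular} if it is odd and unramified in $E$, and $\calO_v$ is a $*$-stable Azumaya algebra over the ring of integers of $E\otimes\Q_v$. All but finitely many primes are regular. For regular $v$, the group $P_v=\bG(\Q_v)\cap\calO_v$ is a hyperspecial parahoric subgroup, whose reduction modulo $v$ is $\SL_m(\F_v)$ or $\SU_m(\F_v)$. For every other prime $v$, let $P_v$ be any parahoric subgroup of $\bG(\Q_v)$. In all cases $P_v$ is compact and open.

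Let $S$ be either empty or a single prime $p$, and put
\[
\Gamma=\{\gamma\in\bG(\Q):\gamma\in P_v\text{ for all primes }v\notin S\}.
\]
As $\bG$ is anisotropic, $\Gamma$ is a uniform lattice in $\bG(\R)\times\prod_{v\in S}\bG(\Q_v)$; see \cite[Ch.~5]{PR}. For a regular prime $q\notin S$, let $\Gamma(q)$ be the subgroup of $\Gamma$ consisting of the $\gamma$ with $\gamma-1\in q\calO_q$. Then
\begin{equation}\label{eq:index}
[\Gamma:\Gamma(q)]\leq q^{m^2-1}.
\end{equation}

\begin{lemma}\label{lem:norm}
If $\gamma\in\Gamma(q)$ is nontrivial, then $q^{-m}\Nrd(\gamma-1)$ is a nonzero element of $E$ that is integral at every finite place not lying above $S$.
\end{lemma}

\begin{proof}
It is nonzero because $A$ is a division algebra. It is integral above $q$, because it is the reduced norm of $(\gamma-1)/q\in\calO_q$. At any other prime $v\notin S$, the element $\gamma$ lies in the compact group $P_v$. Its eigenvalues are therefore integral, and so are those of $(\gamma-1)/q$.
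\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
Take $m=n+1$ and $S=\emptyset$, and choose $*$ so that $\beta_\infty$ has signature $(n,1)$. Then $\Gamma$ is a uniform arithmetic lattice in $\SU(n,1)$. Let $\gamma\in\Gamma(q)$ be nontrivial, and let $\ell\geq0$ be its translation length on complex hyperbolic space. The eigenvalues of $\gamma$ have moduli $e^{\ell},1,\dots,1,e^{-\ell}$. Since a nonzero algebraic integer in $E$ has modulus at least $1$, Lemma \ref{lem:norm} gives
\[
q^{n+1}\leq|\det(\gamma-1)|\leq2^{n+1}e^{\ell}.
\]
Hence $\ell\geq(n+1)\log(q/2)>0$. Thus $\Gamma(q)$ acts freely, and the quotient is a closed manifold of systole at least $(n+1)\log(q/2)$. By \eqref{eq:index}, its volume is $O(q^{n(n+2)})$. It remains to let $q\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graphs}]
Take $S=\{p\}$, and choose $*$ so that $\beta_\infty$ is definite. The remaining choices depend on $d$.
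\begin{itemize}
\item[(a)] For $d=p+1$, take $m=3$ and $E=\Q(\sqrt{-p})$, so that $p$ is ramified in $E$.
\item[(b)] For $d=p^3+1$, take $m=4$, take $E$ so that $p$ is inert in $E$, and choose $*$ so that, in addition, the determinant of $\beta_p$ has odd valuation.
\end{itemize}
Let $\pp$ be the prime of $E$ above $p$. Its norm $\mathrm{N}\pp$ is $p$ in case (a) and $p^2$ in case (b).

Every Hermitian form over $E_p$ in at least three variables is isotropic, and in case (b) the form $\beta_p$ is not hyperbolic. So in both cases $\beta_p$ has Witt index $1$, and the Bruhat--Tits building of $\bG(\Q_p)=\SU(\beta_p)$ is a tree $\calT$. We use the following facts; see \cite[\S2.7, \S3.5.4, and the tables in \S4]{Tits}.
\begin{itemize}
\item The group $\bG(\Q_p)$ acts on $\calT$ properly, transitively on edges, and preserving the bipartition. The edge stabilizers are the Iwahori subgroups.
\item The ends of $\calT$ correspond equivariantly to the isotropic lines of $\beta_p$.
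\item The tree $\calT$ is $(p+1)$-regular in case (a), including when $p=2$, and is $(p^3+1)$-regular in case (b).
\end{itemize}
In case (b), for instance, both kinds of vertex stabilizer have reductive quotient $\mathrm{S}(\mathrm{U}_3\times\mathrm{U}_1)$, and the edges at a vertex correspond to the $p^3+1$ isotropic lines of a three-dimensional Hermitian space over $\F_{p^2}$. Since $\bG(\R)$ is compact, $\Gamma$ is a uniform lattice in $\bG(\Q_p)$, and so acts cocompactly on $\calT$.

We claim that if $\gamma\in\bG(\Q_p)$ has translation length $\ell$ on $\calT$, then
\begin{equation}\label{eq:valuation}
\ord_\pp\det(\gamma-1)\geq-\ell/2.
\end{equation}
If $\ell=0$, then $\gamma$ lies in a compact group, and its eigenvalues are integral. Suppose that $\ell>0$. The two ends of the axis of $\gamma$ give two $\gamma$-invariant isotropic lines. These span a hyperbolic plane, whose orthogonal complement $W$ is nonzero and anisotropic. Let $Z<\bG(\Q_p)$ be the group of elements preserving both lines. An element $z\in Z$ acts on the lines by scalars $\lambda(z)$ and $\overline{\lambda(z)}{}^{-1}$, and on $W$ through the compact group $\mathrm{U}(W)$, so that its other eigenvalues are units.

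The homomorphism $\ord_\pp\circ\,\lambda:Z\to\Z$ has compact kernel. It is onto, because the determinant on $\mathrm{U}(W)$ takes every value of norm $1$. The signed translation length along the axis is a nonzero homomorphism $Z\to2\Z$, which vanishes on compact subgroups. It is therefore a nonzero even multiple of $\ord_\pp\circ\,\lambda$, and so $|\ord_\pp\lambda(\gamma)|\leq\ell/2$. Only one eigenvalue of $\gamma$ fails to be integral, and it has valuation $-|\ord_\pp\lambda(\gamma)|$. This proves \eqref{eq:valuation}.

Now let $\gamma\in\Gamma(q)$ be nontrivial, with translation length $\ell$. By Lemma \ref{lem:norm} and \eqref{eq:valuation}, the number $\Nrd(\gamma-1)$ is a nonzero element of the fractional ideal $q^m\pp^{-\ell/2}$ of $E$. On the other hand, the complex eigenvalues of $\gamma$ have modulus $1$, since $\bG(\R)$ is compact. Taking norms from $E$ to $\Q$, we find that
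\[
q^{2m}(\mathrm{N}\pp)^{-\ell/2}\leq|\Nrd(\gamma-1)|^2\leq2^{2m},
\]
that is,
\begin{equation}\label{eq:girth}
\ell\geq4m\log_{\mathrm{N}\pp}(q/2)=
\begin{cases}
12\log_p(q/2)&\text{in case (a)},\\
8\log_p(q/2)&\text{in case (b)}.
\end{cases}
\end{equation}
In particular, $\Gamma(q)$ acts freely on $\calT$. The quotient $\Gamma(q)\backslash\calT$ is a finite connected $d$-regular bipartite graph, whose girth is the least translation length of a nontrivial element of $\Gamma(q)$.

By \eqref{eq:index}, the number $N$ of vertices of this graph is $O(q^8)$ in case (a) and $O(q^{15})$ in case (b). Thus $\log_{d-1}N$ is at most $8\log_pq+O(1)$ in case (a), and at most $5\log_pq+O(1)$ in case (b). Comparing with \eqref{eq:girth} and letting $q\to\infty$ gives the constants $12/8=3/2$ and $8/5$.
\end{proof}

\begin{remark}
A regular bipartite graph has a perfect matching, and deleting edges does not decrease the girth. For any $d\geq3$, Bertrand's postulate gives a prime $p$ with $d-1\leq p^3\leq8(d-1)$. Deleting perfect matchings from the graphs in case (b), we obtain arbitrarily large $d$-regular graphs of girth at least
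\[
\frac85\cdot\frac{\log(d-1)}{\log(8(d-1))}\cdot\log_{d-1}N-O(1).
\]
The constant $4/3$ is thus exceeded in every sufficiently large degree.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:erdos}]
We repeat case (b) of the preceding proof, keeping track of the dependence on $p$. Take $E=\Q(i)$ and $m=4$, and fix $A$ and $*$ with $\beta_\infty$ definite. The $*$-fixed elements span $A$ over $E$, so one of them has four distinct eigenvalues. It generates a totally real quartic field $F\subset A$ of $*$-fixed elements, on which $\Nrd$ agrees with the norm from $F$ to $\Q$. Choose the order $\calO$ to contain the ring of integers $\calO_F$ of $F$. Fix integral ideals representing the narrow class group of $F$, and let $\Sigma$ be the finite set of primes that either are not regular or divide the norm of one of these ideals.

Let $\mathcal{P}$ be the set of primes $p\notin\Sigma$ that are inert in $E$ and split completely in $F$. The Galois closure of $F$ is real, so by Chebotarev's theorem $\mathcal{P}$ has positive natural density. In particular, it meets $[X,2X]$ for all large $X$.

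Let $p\in\mathcal{P}$. Multiplying a prime of $F$ above $p$ by one of the fixed ideals, we find a totally positive $h\in\calO_F$ whose norm is $p$ times a product of primes in $\Sigma$. Twist $*$ by $h$. The form $\beta_\infty$ remains definite. Before the twist, $\beta_p$ was a scalar multiple of a unimodular form in four variables, so its determinant now has odd valuation. Every prime $v\notin\Sigma\cup\{p\}$ remains regular, since $h$ is a unit of $\calO_v$. We are thus in case (b), with a set $\Sigma$ that does not depend on $p$.

Give $\bG(\Q_p)$ the Haar measure for which Iwahori subgroups have volume $1$. By Prasad's volume formula \cite[Thm.~3.7]{Prasad}, the covolume of $\Gamma$ in $\bG(\Q_p)$ is a constant depending only on $E$ times a product $\prod_ve_v$ over all primes, where
\begin{itemize}
\item $e_p=p^{(3+15)/2}/|\mathbf{T}(\F_p)|$ for a three-dimensional torus $\mathbf{T}$ over $\F_p$, so that $e_p\leq p^9/(p-1)^3$;
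\item $e_v=v^{15}/|\SL_4(\F_v)|$ or $e_v=v^{15}/|\SU_4(\F_v)|$ for $v\notin\Sigma\cup\{p\}$, so that $e_v\leq(1-v^{-2})^{-3}$;
\item $e_v\leq v^{15}$ for $v\in\Sigma$.
\end{itemize}
The covolume of $\Gamma$ is therefore $O(p^6)$, uniformly in $p$. For a prime $q\notin\Sigma\cup\{p\}$, the number of edges of $\Gamma(q)\backslash\calT$ equals the covolume of $\Gamma(q)$, because $\Gamma(q)$ acts freely and $\bG(\Q_p)$ acts transitively on edges. So this graph has $O(p^6q^{15})$ edges, and hence $O(p^3q^{15})$ vertices.

For large $p\in\mathcal{P}$, choose a prime $q\neq p$ with $2p^{k/4}<q<4p^{k/4}$. By \eqref{eq:girth}, the graph $\Gamma(q)\backslash\calT$ has girth greater than $2k$, and so at least $2k+2$. It is $(p^3+1)$-regular, and has at most $Cp^{3(5k+4)/4}$ vertices for a constant $C$ independent of $p$. Given a large $N$, take the largest $p\in\mathcal{P}$ for which this bound is at most $N$. Then $p^3$ is at least a constant multiple of $N^{4/(5k+4)}$. Form the disjoint union of as many copies of the graph as fit on $N$ vertices, and add isolated vertices to reach $N$. At least half of the vertices have degree $p^3+1$, so the resulting graph has at least $Np^3/4$ edges.
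\end{proof}

We end with the problems that remain open. Our improvement for graphs uses the fact that one tree can be the building of groups of different dimensions. There is no such freedom for $\Hyp^2$, and we do not know whether $\sigma_2>4/3$. For graphs, the construction stops at $8/5$, because a Hermitian form of Witt index $1$ over a quadratic extension of $p$-adic fields has at most four variables. Finally, Theorem \ref{thm:complex} shows that the volume bound is asymptotically sharp for complex hyperbolic manifolds as the dimension grows. Is the same true in the real case, that is, does $n\sigma_n$ tend to $2$?

\end{document}
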